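\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfalpha}{\boldsymbol{\alpha}}
\newcommand{\bftheta}{\boldsymbol{\theta}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
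\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{On restriction estimates for discrete algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a discrete restriction estimate for the integer points of an arbitrary
algebraic variety, and in particular for the graph of any integer polynomial.
It involves only the dimension $k$ of the variety and the largest dimension $w$
of an affine subspace of it spanned by integer points.
Up to a factor $N^\eps$, it is sharp for every variety when
$2 \leq p \leq 2 + \frac{4}{k-w}$, and for every quadratic form when $p \geq 2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\bfP = (P_1,\dots,P_c)$ be a tuple of integer polynomials in $d$ variables,
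and let $V, W \subset \C^d$ be algebraic sets cut out by integer polynomials.
We write $k = \dim V$ and $X = (V \smallsetminus W) \cap \Z^d$,
and we assume that $X$ is not empty.
Our subject is the restriction problem for the discrete variety
\begin{align*}
	S = \{\, (\bfP(\bfn),\bfn) \,:\, \bfn \in X \,\},
\end{align*}
which asks for the size of the moments of
\begin{align*}
	F_a(\bfalpha,\bftheta)
	&= \sum_{\bfn} a(\bfn) e( \bfalpha \cdot \bfP(\bfn) + \bftheta \cdot \bfn )
	&&(\bfalpha \in \T^c, \bftheta \in \T^d)
\end{align*}
when $a$ is supported on $X \cap [-N,N]^d$.
The case $V = \C^d$, $W = \varnothing$, $c = 1$ is the periodic Strichartz problem
for a polynomial dispersion relation.
The case $c = 0$ concerns the integer points of a variety such as a sphere.

For the paraboloid, the problem was posed by Bourgain~\cite{Bourgain}
and solved up to a factor $N^\eps$ by Bourgain and Demeter~\cite{BD1},
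by means of decoupling.
They went on to treat indefinite forms, and we quote their result
in the version given by Henriot and Hughes~\cite[Theorem~1.1]{HH}.

\begin{theorem}[Bourgain--Demeter~\cite{BD2}]
\label{thm:BD}
Let $X = \Z^d$, and let $\bfP$ consist of one non-degenerate indefinite
quadratic form $R$ with integer matrix.
Let $s$ be the smaller of the two indices in the signature of $R$. Then
\begin{align*}
	\| F_a \|_p^p \lesssim_\eps
	\begin{cases}
		N^{\frac{sp}{2} - s + \eps} \| a \|_2^p
		& \text{for $2 \leq p \leq \frac{2(d-s+2)}{d-s}$,} \\
		N^{\frac{dp}{2} - (d+2)} \| a \|_2^p
		& \text{for $p > \frac{2(d-s+2)}{d-s}$.}
	\end{cases}
\end{align*}
\end{theorem}

Henriot and Hughes~\cite[Theorem~1.2]{HH} showed that the second bound
survives at smaller exponents once the small values of $F_a$ are discarded:
for a suitable constant $C$,
\begin{align}
\label{eq:HH}
	\int_{|F_a| \geq CN^{d/4} \|a\|_2} |F_a|^p
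	\lesssim N^{\frac{dp}{2} - (d+2)} \| a \|_2^p
	\qquad \text{for $p > \tfrac{2(d+2)}{d}$.}
\end{align}
This fits the known examples for the first bound,
which are supported on linear subspaces.
Two questions arise.
Are the rational subspaces of $S$ the only obstruction,
although $s$ is an invariant of $R$ over the reals?
And does a statement of this kind hold beyond quadratic forms?
We answer both questions, for every variety.

Call a \emph{flat} any affine subspace of $\C^d$ which is spanned by points of $X$,
which lies in $V$, and on which $\bfP$ is an affine map.
Let $w$ be the largest dimension of a flat, so that $0 \leq w \leq k$.
To obtain uniform estimates, we fix an integer $\Delta \geq 1$ which bounds $d$, $c$,
the number of equations of $V$ and $W$, and the degrees of these equations and of the $P_i$.
We let $N \geq 2$, and we allow all coefficients to be as large as $N^\Delta$.

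\begin{theorem}
\label{thm:main}
For every $p \geq 2$, every $\eps > 0$ and every sequence $a$
supported on $X \cap [-N,N]^d$, we have
\begin{align}
\label{eq:main}
	\| F_a \|_p^p \lesssim_{\Delta,p,\eps}
	N^\eps \big( N^{\frac{wp}{2} - w} + N^{\frac{kp}{2} - (k+2)} \big) \| a \|_2^p.
\end{align}
\end{theorem}

There is no hypothesis of curvature, smoothness or irreducibility,
and none on the number of variables.
The first term dominates for $p \leq 2 + \frac{4}{k-w}$,
and it is attained by a sequence supported on a flat.
In that range, the best constant in $\|F_a\|_p \leq K \|a\|_2$ is therefore
\begin{align*}
	K = N^{w (\frac12 - \frac1p) + o(1)}
\end{align*}
for every fixed $S$.
In particular, $\|F_a\|_{2+4/k} \lesssim_\eps N^\eps \|a\|_2$ holds
if and only if no line is a flat.
For instance, it holds for any polynomial in $k$ variables whose leading form
has degree at least two and no non-trivial rational zero.
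This includes Selmer's form $3n_1^3 + 4n_2^3 + 5n_3^3$,
whose graph contains lines over $\R$ and over every $\Q_\ell$.

Quadratic forms attain both terms of~\eqref{eq:main},
and no better exponents can be given in terms of $k$ and $w$
(see Appendix~\ref{sec:sharp}).
With the help of~\eqref{eq:HH} we obtain the correct exponents
for every surface considered in~\cite{HH}.

\begin{corollary}
\label{cor:witt}
Theorem~\ref{thm:BD} holds with $s$ replaced by the Witt index of $R$ over $\Q$,
that is, by the largest dimension of a subspace of $\Q^d$ on which $R$ vanishes.
Apart from the $\eps$, the resulting exponents of $N$ are sharp for every $R$ and every $p \geq 2$.
\end{corollary}

For example, $n_1^2 + n_2^2 - 3n_3^2 - 3n_4^2$ has $s = 2$ and Witt index $0$,
so it behaves like a definite form.

Most of the work goes into the following inverse theorem.
It says that, on a set carrying almost all of its $L^2$ mass,
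$F_a$ is dominated by a square function built from flats.

\begin{theorem}
\label{thm:inverse}
Let $\eps, \eta \in (0,1)$, and let $N$ be large in terms of $\Delta,\eps,\eta$.
For every $a$ supported on $X \cap [-N,N]^d$ there are finitely many sequences $b_j$,
each supported on the points of $X \cap [-N \log N, N \log N]^d$ in a single flat, such that
\begin{align*}
	\sum_j \| b_j \|_2^2 \leq N^\eps \| a \|_2^2
	\qquad\text{and}\qquad
	\int_{|F_a|^2 > \sum_j |F_{b_j}|^2} |F_a|^2 \leq \eta \| a \|_2^2.
\end{align*}
\end{theorem}

The closest earlier results concern the case $k = 2$, $p = 4$.
Guth, Maldague and Oh~\cite{GMO} proved an $\ell^2$ decoupling theorem
for smooth surfaces in $\R^3$, and Liang, Shen and Wang~\cite{LSW}
found the sharp $L^4$ estimate for diagonal binary forms.
Jing and Wu~\cite{JW} showed that lines are the only obstruction to
near-diagonal additive energy for finite subsets of an algebraic surface in $\R^3$,
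and Hu~\cite{Hu} obtained energy bounds in higher dimensions.
When $k \geq 3$ the exponent $2 + 4/k$ lies strictly between $2$ and $4$,
so it is out of reach of a count of solutions.
For surfaces of higher degree, the circle method gives supercritical
and truncated estimates, as in~\cite{HHk} and~\cite{CHP}.

The proof does not use decoupling.
We fix a prime $q$ and look at $F_a$ on the cosets of the $q^j$-torsion of the torus.
On each coset we take a polynomial of least degree that vanishes modulo $q^j$
at the frequencies present there.
Minimality forces its gradients to be transverse, and the Loomis--Whitney inequality
then lets us split the frequencies into cosets of a sublattice at a small cost.
This step adapts the broad--narrow analysis of Bourgain and Guth~\cite{BG}
and Guth's proof~\cite{Guth} of the multilinear Kakeya inequality of~\cite{BCT}.
The difficulty is that the sublattice varies from one coset to the next,
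and cutting $F_a$ accordingly could move its frequencies off $S$.
We show that the cuts can be made almost invariant under the $\ell$-torsion
for all small primes $\ell$.
The pieces then essentially satisfy the equations of $S$ modulo all these primes,
hence over $\Z$, and the argument can be repeated until only flats remain.

To pass from Theorem~\ref{thm:inverse} to Theorem~\ref{thm:main},
we approximate the projection onto $S$ by an average of projections modulo primes.
This idea is due to Wei~\cite{Wei}, who was motivated by work of Lewko on the squares,
and who used it to derive the endpoint estimate for the paraboloid from a subcritical one.
We add the observation that a flat has few points in each residue class,
which produces the exponent $2 + \frac{4}{k-w}$ in place of $2 + \frac4k$.

We close with the limits of the result.
For a given variety, the range in which the first term of~\eqref{eq:main}
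is the truth may be longer, as it is for the moment curve~\cite{BDG}.
For the sphere and for the curve $(n,n^3)$ we recover only the known exponents
$\frac{2(d+1)}{d-1}$ and $6$.
The factor $N^\eps$ cannot always be removed~\cite{Bourgain}.
Finally, the method is arithmetic: it applies neither to arbitrary real point sets
nor to irrational forms on a bounded time interval.

\section{Notation}
\label{sec:notat}

We write $e(t) = e^{2\pi i t}$, and compact groups carry their Haar probability measure.
The \emph{spectrum} of a function on $\T^r$ is the support of its Fourier coefficients,
and $\Pi_\Omega$ is the Fourier projection onto $\Omega \subset \Z^r$.
For a closed subgroup $H$ of $\T^r$ we let $H^\perp \subset \Z^r$ be its annihilator,
and we put $A_H \phi(x) = \int_H \phi(x+y) \,\mathrm{d}y$.
We write $H_m$ for the $m$-torsion subgroup, so that $H_m^\perp = m\Z^r$,
and we abbreviate $A_{H_m}$ to $A_m$.

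Two facts are used throughout. The first is the identity
\begin{align}
\label{eq:square}
	A_H |f|^2 = \sum_{\theta \in \Z^r / H^\perp} |\Pi_\theta f|^2,
\end{align}
which we need when $H$ is finite or $f$ is a trigonometric polynomial.
The second is that if $\Omega$ is a union of classes modulo $m$,
then $\Pi_\Omega$ is a linear combination of translations by elements of $H_m$.
It therefore commutes with multiplication by $H_m$-invariant functions.

The letters $q$ and $\ell$ denote primes, and $\nu = c + d$.
Implied constants may always depend on $\Delta$.

\section{Congruence models and flat majorants}
\label{sec:models}

Choose an integer $N' = N^{O(1)}$ such that the box
$B = [-N',N']^c \times [-N,N]^d$ contains $(\bfP(\bfn),\bfn)$ for all $\bfn \in [-N,N]^d$.
Then $F_a$ is a function on $\T^\nu$ with spectrum in $S \cap B$.
We write $\kappa B$ for the dilate of $B$ by $\kappa$,
and $\calV \subset \C^\nu$ for the graph of $\bfP$ over $V$.

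For a prime $\ell$, let $S_\ell$ be the set of $\xi \in \Z^\nu$
which are congruent modulo $\ell$ to an integer point of $\calV$,
and whose last $d$ coordinates violate some equation of $W$ modulo~$\ell$.
(The empty set is given the equation $1 = 0$.)
The following facts are checked in Appendix~\ref{sec:count}.

\begin{proposition}
\label{prop:models}
The set $S_\ell$ is a union of $O(\ell^k)$ classes modulo $\ell$,
and $|S \cap B| \lesssim N^k$.
For each integer point $\xi \in NB$, there are $O(\log N)$ primes $\ell$
with $1_{S_\ell}(\xi) \neq 1_S(\xi)$.
\end{proposition}

We say that a subset of $S$ is \emph{flat} if its affine span lies in $\calV$.
That span is then the graph of $\bfP$ over a flat.
Let $\calD$ be the cone of finite sums $\rho = \sum_j |h_j|^2$,
where each $h_j$ has a flat spectrum contained in $S \cap (\log N) B$.
By~\eqref{eq:square}, every $A_H$ maps $\calD$ to itself.
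The points of a flat set are determined by $w$ of their last $d$ coordinates,
so~\eqref{eq:square} and the Cauchy--Schwarz inequality give
\begin{align}
\label{eq:flatbound}
	A_\ell \rho \leq \Big( 1 + \frac{2N \log N}{\ell} \Big)^{w} \int \rho
	\qquad (\rho \in \calD).
\end{align}

For $K > 0$ and an integrable function $\phi \geq 0$ on $\T^\nu$, we define
\begin{align*}
	\omega_K(\phi) = \inf_{\rho \in \calD}
	\Big( \int (\phi - \rho)_+ + \frac{1}{K} \int \rho \Big).
\end{align*}
This quantity is non-increasing in $K$, and it is monotone and subadditive in $\phi$.
Since $\omega_K(\phi) \leq \int \phi$, we also have
\begin{align}
\label{eq:lipschitz}
	\omega_K(\phi) \leq \omega_K(\phi') + \| \phi - \phi' \|_1.
\end{align}
The next lemma allows us to lose a large factor pointwise
without enlarging the error term.

\begin{lemma}
\label{lem:transfer}
For every closed subgroup $H$ and all $K, K' > 0$, we have
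\begin{align*}
	\omega_{KK'}\big( \min( \phi, K' A_H \phi ) \big) \leq \omega_K( A_H \phi ).
\end{align*}
\end{lemma}

\begin{proof}
By Jensen's inequality, the infimum defining $\omega_K(A_H \phi)$
may be restricted to $H$-invariant $\rho$.
For such a $\rho$, let $t = \min(1, \rho / A_H \phi)$, with $t = 1$ where $A_H \phi = 0$.
Then
\begin{align*}
	\min( \phi, K' A_H \phi ) \leq t K' A_H \phi + (1-t) \phi \leq K' \rho + (1-t) \phi.
\end{align*}
Since $t$ is $H$-invariant, we have
$\int (1-t) \phi = \int (1-t) A_H \phi = \int (A_H \phi - \rho)_+$.
It remains to use $K' \rho$ as the majorant on the left-hand side.
\end{proof}

\section{A broad estimate}
\label{sec:broad}

In this section we fix integers $r, m, b \geq 1$ and $T \geq 2$,
a prime $q$ and a number $\beta \in (0,1]$, and we put $M = q^{Tb}$.
Let $U \in \Z[\xi_1,\dots,\xi_r]$ have degree less than $q$
and be non-constant modulo $q$.
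Let $g$ be a bounded measurable function on $\T^r$
such that $U \equiv 0 \bmod M^T$ on its spectrum.

For a class $\theta$ modulo $q^b$, let $\phi_\theta = A_{q^b m} |\Pi_\theta g|^2$.
These functions sum to $\phi = A_{q^b m} |g|^2$.
We say that $\theta$ is \emph{present} at $x$ if
$\phi_\theta(x) \geq \beta q^{-rb} \phi(x)$.
Thus some class is always present, and
\begin{align}
\label{eq:absent}
	\sum_{\theta \text{ not present at } x} \phi_\theta(x) \leq \beta \phi(x).
\end{align}
We call $x$ \emph{narrow} if there is an integer polynomial $U'$,
non-zero modulo $q$ and with $\deg U' < \deg U$,
which vanishes modulo $q^b$ on all the classes present at $x$.
Otherwise we call $x$ \emph{broad}.

Write $\nabla U(\xi) = \sum_\alpha \gamma_\alpha \xi^\alpha$,
and let $\Gamma \subset \Z^r$ be the group generated by the vectors $\gamma_\alpha$.
We consider the increasing sequence of finite groups
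\begin{align*}
	G_t = H_{Mm} + M^{-t} \Gamma \subset \T^r \qquad (1 \leq t \leq T),
\end{align*}
which starts from $G_1 = H_{Mm}$, and we put $G = G_T$.
Some $\gamma_\alpha$ is non-zero modulo $q$, and so
\begin{align}
\label{eq:order}
	|G| \geq M^T.
\end{align}
In each class $\tau$ modulo $M$ we pick a point $\xi_\tau$,
and we let $\psi_{\tau,t} = A_{G_t} |\Pi_\tau g|^2$.
A tuple $(\tau_0,\dots,\tau_r)$ of such classes, with repetitions allowed,
is \emph{transverse} if the vectors $\nabla U(\xi_{\tau_i})$
generate a subgroup of index at most $q^{rb}$ in $\Gamma / M\Gamma$.

\begin{lemma}
\label{lem:LW}
For every transverse tuple, we have
\begin{align*}
	A_G \prod_{i=0}^r \psi_{\tau_i,1}^{1/r} \leq M^{r+1} \big( A_G |g|^2 \big)^{1 + 1/r}.
\end{align*}
\end{lemma}

\begin{proof}
Let $1 \leq t < T$.
We first show that $\psi_{\tau,t}$ is invariant under translation by
$M^{-t-1} \nabla U(\xi_\tau)$.
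Each of its frequencies has the form $\zeta = \xi' - \xi$,
where $\xi, \xi' \in \tau$ lie in the spectrum of $g$ and $\zeta \in G_t^\perp$.
Hence $M$ divides $\zeta$, and $M^t$ divides every coefficient
$\gamma_\alpha \cdot \zeta$ of the directional derivative $\partial_\zeta U$.
It follows that $M^{t+1}$ divides $\partial_\zeta^j U$ for all $j \geq 2$.
Since $\deg U < q$, Taylor's formula gives
\begin{align*}
	\nabla U(\xi) \cdot \zeta \equiv U(\xi') - U(\xi) \equiv 0 \bmod M^{t+1}.
\end{align*}
We may replace $\xi$ by $\xi_\tau$ on the left,
because $\nabla U(\xi) - \nabla U(\xi_\tau) \in M\Gamma$.
This proves the invariance.

Now let $v_i = M^{-t-1} \nabla U(\xi_{\tau_i})$, and let $G'$ be the group
generated by $G_t$ and the $v_i$.
As $G_{t+1}/G_t$ is a quotient of $\Gamma/M\Gamma$,
the index of $G'$ in $G_{t+1}$ is at most $q^{rb}$.
On $G_t$-invariant functions, $A_{G'}$ is the average of the translations by
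$\sum_i u_i v_i$ with $u \in (\Z/M\Z)^{r+1}$,
and the translate of $\psi_{\tau_i,t}$ does not depend on $u_i$.
The Loomis--Whitney inequality~\cite{LW} states that
$\E \prod_i \psi_i^{1/r} \leq \prod_i (\E \psi_i)^{1/r}$
for non-negative functions $\psi_0,\dots,\psi_r$ of $r+1$ independent variables,
when $\psi_i$ does not depend on the $i$-th one.
Writing $\Psi_t = \prod_i \psi_{\tau_i,t}^{1/r}$, we obtain
\begin{align*}
	A_{G'} \Psi_t
	\leq \prod_{i=0}^r ( A_{G'} \psi_{\tau_i,t} )^{1/r}
	\leq q^{(r+1)b} \Psi_{t+1}.
\end{align*}
Therefore $A_G \Psi_t \leq q^{(r+1)b} A_G \Psi_{t+1}$.
We iterate this, and we conclude with the bound $\psi_{\tau,T} \leq A_G |g|^2$.
\end{proof}

\begin{lemma}
\label{lem:tuple}
If $x$ is broad, there is a transverse tuple such that
$\psi_{\tau_i,1}(x) \geq \beta M^{-4r} m^{-r} |g(x)|^2$ for every $i$.
\end{lemma}

\begin{proof}
Let $\theta$ be present at $x$. We have
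\begin{align*}
	\sum_{\tau \subset \theta} \psi_{\tau,1}(x)
	= A_{Mm} |\Pi_\theta g|^2(x)
	\geq M^{-r} \phi_\theta(x)
	\geq \beta M^{-2r} \phi(x)
	\geq \beta M^{-3r} m^{-r} |g(x)|^2.
\end{align*}
So we can select a class $\tau \subset \theta$ obeying the required lower bound.
Let $\Gamma'$ be the subgroup of $\Gamma/M\Gamma$ generated by the vectors
$\nabla U(\xi_\tau)$ of the selected classes.

Suppose that $\Gamma'$ has index larger than $q^{rb}$.
The quotient is an abelian $q$-group with at most $r$ generators,
so there is a surjective homomorphism $\chi : \Gamma \rightarrow \Z/q^b\Z$
which kills all these vectors.
The polynomial $\sum_\alpha \chi(\gamma_\alpha) \xi^\alpha$ then
vanishes on every class present at $x$.
Its degree is less than $\deg U$, and it is non-zero modulo $q$ because $\chi$ is onto.
This contradicts the broadness of $x$.

Finally, $\Gamma'/q\Gamma'$ has dimension at most $r$, so $\Gamma'$ is already generated
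by at most $r$ of the selected vectors.
We complete their classes to a tuple of length $r+1$ with any selected class.
\end{proof}

Together, the two lemmas show that $|g|^2$ rarely exceeds
its average over $G$ by much at a broad point.

\begin{proposition}
\label{prop:broad}
There is a constant $C = C(r)$ such that, with $K = (Mm/\beta)^C$
and $E$ the set of broad points,
\begin{align*}
	\int_{E \cap \{ |g|^2 > K A_G |g|^2 \}} |g|^2 \leq \beta \| g \|_2^2.
\end{align*}
\end{proposition}

\begin{proof}
There are at most $M^{r(r+1)}$ tuples.
Summing Lemma~\ref{lem:LW} over the transverse ones and using Lemma~\ref{lem:tuple}, we get
\begin{align*}
	A_G \big( 1_E |g|^{2+2/r} \big) \leq (Mm/\beta)^{C'} \big( A_G |g|^2 \big)^{1+1/r}
\end{align*}
for some $C' = C'(r)$. The integral in question is therefore at most
\begin{align*}
	K^{-1/r} \int_{A_G |g|^2 > 0} 1_E |g|^{2+2/r} \big( A_G |g|^2 \big)^{-1/r}
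	\leq K^{-1/r} (Mm/\beta)^{C'} \| g \|_2^2,
\end{align*}
and we take $C = r(C'+1)$.
\end{proof}

\section{Descent to flats}
\label{sec:descent}

The goal of this section is Theorem~\ref{thm:inverse}.
For a non-zero trigonometric polynomial $f$ on $\T^\nu$,
let $\Lambda(f)$ be the lattice generated by the differences of its frequencies.
The main step replaces $f$ by functions with much smaller lattices.

\begin{proposition}
\label{prop:descent}
For every $\eps \in (0,1)$ there is $\delta = \delta(\Delta,\eps) > 0$,
and for every $\eta \in (0,1)$ there is $C_1 = C_1(\Delta,\eps,\eta) \geq 1$,
such that the following holds when $N$ is large in terms of $\Delta,\eps,\eta$.
Let $1 \leq \kappa \leq \log N$, and suppose that the spectrum of $f$
lies in $S \cap \kappa B$ and is not flat.
Then there are finitely many functions $h_j$ and numbers $I_j \in [N^\delta,N]$ such that:
\begin{enumerate}
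\item the spectrum of $h_j$ lies in $S \cap C_1 \kappa B$, and in a translate of
a subgroup of $\Lambda(f)$ of finite index at least $I_j$;
\item $\sum_j \| h_j \|_2^2 \leq \Delta \| f \|_2^2$;
\item for every $K > 0$, we have
$\omega_K(|f|^2) \leq \eta \| f \|_2^2 + \sum_j \omega_{K I_j^{-\eps}}( |h_j|^2 )$.
\end{enumerate}
\end{proposition}

We first set up the proof. It is enough to obtain (3) with $O(\sqrt\eta)$ in place of $\eta$,
and we may assume that $\|f\|_2 = 1$.

Let $r \geq 1$ be the rank of $\Lambda(f)$.
We identify the coset of $\Lambda(f)$ containing the spectrum with $\Z^r$
by an affine bijection, and we keep the names $S$, $S_\ell$, $\kappa B$
for the preimages of these sets.
Then $S_\ell$ is still a union of classes modulo $\ell$.
A function with spectrum in the coset corresponds to a function $h$ on $\T^r$,
and its modulus is $|h| \circ \pi$ for a fixed surjective homomorphism
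$\pi : \T^\nu \rightarrow \T^r$.
We work on $\T^r$ and write $\omega_K(\phi)$ for $\omega_K(\phi \circ \pi)$.
Lemma~\ref{lem:transfer} remains valid, as we may apply it to $\pi^{-1}(H)$.
Since the spectrum is not flat, some equation of $\calV$ restricts to
a non-zero polynomial on $\Z^r$.
Dividing by its content, we get a polynomial $U_0$ of degree at most $\Delta$,
with coprime integer coefficients, which vanishes on $S$.

Let $C \geq 1$ be admissible in Proposition~\ref{prop:broad} for all ranks up to $2\Delta$.
Put $T = \lceil 2C/\eps \rceil$ and $\delta = \frac12 T^{-2\Delta}$,
and choose a prime $q \in [N^\delta, N^{2\delta}]$.
We use the moduli
\begin{align*}
	q_i = q^{T^{2i}} \in [N^\delta, N] \qquad (0 \leq i \leq \Delta).
\end{align*}

Let $\calY_i$ be the family of subsets of $\Z^r$ defined by a system of congruences
$U \equiv 0 \bmod q_i$ of degree at most $\Delta$, one of which is $U_0 \equiv 0$.
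It is finite and closed under intersection.
For $Y \in \calY_i$, the polynomials vanishing modulo $q_i$ on $Y$
form a subgroup of the integer polynomials of degree at most $\Delta$,
and we write its index as $q^{\rk Y}$.
The integer $\rk Y$ increases strictly with $Y$, and it lies between $0$ and
$J = T^{2\Delta} \binom{3\Delta}{\Delta}$.
It is essential that $J$ does not depend on $N$.

An \emph{$(i,m)$-field} is a measurable $H_{q_i m}$-invariant map
$Z : \T^r \rightarrow \calY_i$.
With $\mathrm{d}\mu = |f|^2 \,\mathrm{d}x$, we define its size and its defect by
\begin{align*}
	\size(Z) = \int \rk Z \,\mathrm{d}\mu,
	\qquad
	\dfc(Z) = \int \sum_{\substack{\theta \bmod q_i \\ \theta \not\subset Z(x)}}
	|\Pi_\theta f(x)|^2 \,\mathrm{d}x.
\end{align*}
A field of small defect thus describes the frequencies of $f$ that matter at each point.
Note that $\dfc(Z \cap Z') \leq \dfc(Z) + \dfc(Z')$, and that
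\begin{align}
\label{eq:defect}
	\dfc(Z) = \sum_{Y \in \calY_i} \| (1 - \Pi_Y)( 1_{Z = Y} f ) \|_2^2.
\end{align}

The next lemma provides fields that are almost minimal,
and along which $f$ can be cut while essentially staying on $S$.

\begin{lemma}
\label{lem:cut}
There are an integer $m \leq (\log N)^{O_{\eps,\eta}(1)}$,
a number $\beta$ with $1 \lesssim_{\eps,\eta} \beta \leq \eta$,
and $(i,m)$-fields $Z_i$ of defect at most $\beta$ for $0 \leq i \leq \Delta$,
with the following properties.
\begin{enumerate}
\item[(a)] If $Z$ is an $(i,m)$-field with $\dfc(Z) \leq 4\beta$,
then $\mu\{ Z_i \not\subset Z \} \leq 2\eta$.
\item[(b)] For a suitable $C_1 = C_1(\Delta,\eps,\eta)$, the functions
$f_{i,Y} = 1_{Z_i = Y} f$ and $h_{i,Y} = \Pi_{S \cap C_1 \kappa B} f_{i,Y}$ satisfy
$\sum_Y \| f_{i,Y} - h_{i,Y} \|_2^2 \lesssim \eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\calR$ be the set of primes up to $(\log N)^2$.
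Let $\sigma_i(m,\beta) \in [0,J]$ be the infimum of the sizes of
the $(i,m)$-fields of defect at most $\beta$.
Such fields exist, since the constant field defined by $U_0$ has defect zero.
The quantity $\sigma_i(m,\beta)$ can only grow when $\beta$ decreases
or $m$ is replaced by a multiple.

Start from $(m,\beta) = (1,\eta)$.
As long as $\sigma_i(m\ell,\beta) > \sigma_i(m,5\beta) + \eta$
for some $i$ and some $\ell \in \calR$, replace $(m,\beta)$ by $(m\ell,\beta/5)$.
Each replacement increases $\sum_i \sigma_i(m,5\beta)$ by more than $\eta$,
so the process stops within $(\Delta+1)J/\eta$ steps.
The final $m$ and $\beta$ have the announced sizes.
Writing $\sigma_i = \sigma_i(m,5\beta)$, we have
\begin{align}
\label{eq:stable}
	\sigma_i(m,\beta) \leq \sigma_i(m\ell,\beta) \leq \sigma_i + \eta
	\qquad (0 \leq i \leq \Delta,\ \ell \in \calR).
\end{align}
Choose an $(i,m)$-field $Z_i$ with $\dfc(Z_i) \leq \beta$
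and $\size(Z_i) \leq \sigma_i + 2\eta$.

If $Z$ is as in (a), then $\dfc(Z_i \cap Z) \leq 5\beta$,
and so $\size(Z_i \cap Z) \geq \sigma_i$.
Since $\rk$ is integer-valued and strictly increasing,
\begin{align*}
	\mu\{ Z_i \not\subset Z \} \leq \size(Z_i) - \size(Z_i \cap Z) \leq 2\eta.
\end{align*}
This proves (a).
If moreover $\size(Z) \leq \sigma_i + 3\eta$, the same argument gives
$\mu\{ Z \not\subset Z_i \} \leq 3\eta$, and therefore
\begin{align}
\label{eq:unique}
	\sum_Y \| f_{i,Y} - 1_{Z = Y} f \|_2^2 = 2\mu\{ Z \neq Z_i \} \leq 10\eta.
\end{align}

To prove (b), fix $i$ and consider the probability measure
$\varsigma(\xi) = \sum_Y |\wh{f_{i,Y}}(\xi)|^2$ on $\Z^r$.
We must show that it gives mass $O(\eta)$ to the complement of $S \cap C_1 \kappa B$.

We begin with the box.
The set $\kappa B$ is defined by $\nu$ inequalities $|l(\xi)| \leq \kappa$,
where $l(\xi) = l_0 + y \cdot \xi$ is a real affine function.
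Fix one of them, and let $\mathcal{T}_t h(x) = e(t l_0) h(x + ty)$,
which is the Fourier multiplier with symbol $e(t l(\xi))$.
For $|t| \leq t_0 = \beta/(4\pi J \kappa)$,
we have $\| \mathcal{T}_t f - f \|_2 \leq \beta/(2J)$.
By the Cauchy--Schwarz inequality, both
\begin{align*}
	\big\| |\mathcal{T}_t f|^2 - |f|^2 \big\|_1
	\qquad\text{and}\qquad
	\sum_{\theta \bmod q_i} \big\| |\mathcal{T}_t \Pi_\theta f|^2 - |\Pi_\theta f|^2 \big\|_1
\end{align*}
are then at most $\beta/J$.
So the translated field $Z = Z_i(\,\cdot + ty)$ has defect at most $2\beta$
and size at most $\sigma_i + 3\eta$, and~\eqref{eq:unique} applies to it.
Since $\mathcal{T}_t f_{i,Y} = 1_{Z = Y} \mathcal{T}_t f$, we deduce that
\begin{align*}
	\sum_\xi | e(t l(\xi)) - 1 |^2 \varsigma(\xi)
	= \sum_Y \| \mathcal{T}_t f_{i,Y} - f_{i,Y} \|_2^2 \lesssim \eta.
\end{align*}
When $|l(\xi)| \geq 1/t_0$, the average of $| e(t l(\xi)) - 1 |^2$
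over $|t| \leq t_0$ is at least $1$.
Hence $\varsigma$ has mass $O(\eta)$ outside $C_1 \kappa B$,
as soon as $C_1 \geq 4\pi J/\beta$.

Now let $\ell \in \calR$.
By~\eqref{eq:stable} there is an $(i,m\ell)$-field $Z$ of defect at most $\beta$
and size at most $\sigma_i + 2\eta$.
It is also an $(i,m)$-field, so~\eqref{eq:unique} applies.
The sets $\{ Z = Y \}$ are $H_\ell$-invariant, and therefore
\begin{align*}
	\sum_Y \| (1 - \Pi_{S_\ell}) ( 1_{Z = Y} f ) \|_2^2 = \| (1 - \Pi_{S_\ell}) f \|_2^2.
\end{align*}
It follows that
\begin{align*}
	\varsigma( \Z^r \smallsetminus S_\ell ) \leq 20\eta + 2 \| (1 - \Pi_{S_\ell}) f \|_2^2.
\end{align*}
We average over $\ell \in \calR$ and use Proposition~\ref{prop:models} on both sides.
The last term has average $O(\log N/|\calR|)$, which is at most $\eta$ for large $N$.
Every point of $C_1 \kappa B \smallsetminus S$ lies outside $S_\ell$
for at least half of the primes in $\calR$.
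Hence $\varsigma( C_1 \kappa B \smallsetminus S ) \lesssim \eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Take $m$, $\beta$ and the fields $Z_i$ from Lemma~\ref{lem:cut}.
For large $N$ we have $q > \Delta$ and $q \geq m/\beta$.
For each non-empty $Y \in \calY_i$, choose an integer polynomial $U_Y$ of least degree
which is non-zero modulo $q$ and vanishes modulo $q_i$ on $Y$.
Call this degree $\deg_i Y$.
The polynomial $U_0$ is a candidate, and $U_Y$ cannot be constant modulo $q$.
Hence $1 \leq \deg_i Y \leq \Delta$.

Let $1 \leq i \leq \Delta$.
The function $g_{i,Y} = \Pi_Y f_{i,Y}$ vanishes outside $\{ Z_i = Y \}$.
By~\eqref{eq:defect}, the sum $g_i = \sum_Y g_{i,Y}$ satisfies
\begin{align}
\label{eq:fg}
	\| g_i \|_2 \leq 1, \qquad
	\| f - g_i \|_2^2 = \sum_Y \| f_{i,Y} - g_{i,Y} \|_2^2 \leq \beta.
\end{align}
For $Y \neq \varnothing$ we apply Section~\ref{sec:broad} to $g_{i,Y}$ and $U_Y$,
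with $q^b = q_{i-1}$ and $M^T = q_i$.
By~\eqref{eq:order} this gives a group $G_{i,Y}$ of order at least $q_i$.
The constant of Proposition~\ref{prop:broad} is at most
$M^{2C} = q_i^{2C/T} \leq q_i^\eps$.
Let $E_{i,Y}$ be the set of points of $\{ Z_i = Y \}$ that are broad for $g_{i,Y}$.

We claim that the sets $E_{i,Y}$ cover $\T^r$ up to a set of $\mu$-measure $O(\eta)$.
To see this, we define an $(i-1,m)$-field $Z$.
If $Z_i(x) = Y \neq \varnothing$ and $x$ is narrow for $g_{i,Y}$,
let $U'$ be the first polynomial witnessing this in some fixed enumeration, and let
$Z(x) = \{ U_0 \equiv U' \equiv 0 \bmod q_{i-1} \}$.
Otherwise let $Z(x) = \{ U_0 \equiv 0 \bmod q_{i-1} \}$.
On $\{ Z_i = Y \}$ we have $\Pi_\theta g_i = \Pi_\theta g_{i,Y}$
for all classes $\theta$ modulo $q_{i-1}$.
A class not contained in $Z(x)$ either misses the spectrum of $g_i$ or is not present at~$x$.
Averaging over $H_{q_{i-1} m}$ and using~\eqref{eq:absent}, we find that
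\begin{align*}
	\int \sum_{\theta \not\subset Z(x)} |\Pi_\theta g_i(x)|^2 \,\mathrm{d}x
	\leq \beta \| g_i \|_2^2 \leq \beta.
\end{align*}
By~\eqref{eq:fg} and the triangle inequality, $\dfc(Z) \leq 4\beta$.
So Lemma~\ref{lem:cut}(a) gives $Z_{i-1} \subset Z$ outside a set of $\mu$-measure $2\eta$.
Also $\mu\{ Z_i = \varnothing \} \leq \beta$ for $0 \leq i \leq \Delta$, by~\eqref{eq:defect}.
A point $x$ outside all these exceptional sets and outside every $E_{i,Y}$ would satisfy
\begin{align*}
	1 \leq \deg_0 Z_0(x) < \deg_1 Z_1(x) < \dots < \deg_\Delta Z_\Delta(x) \leq \Delta.
\end{align*}
This is impossible, and the claim follows.

We now use the claim with~\eqref{eq:lipschitz} and~\eqref{eq:fg},
then Proposition~\ref{prop:broad} with Lemma~\ref{lem:transfer},
and finally~\eqref{eq:lipschitz} with~\eqref{eq:fg} and Lemma~\ref{lem:cut}(b).
This yields
\begin{align*}
	\omega_K(|f|^2)
	&\leq O(\sqrt\eta) + \sum_{i,Y} \omega_K\big( 1_{E_{i,Y}} |g_{i,Y}|^2 \big) \\
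	&\leq O(\sqrt\eta) + \sum_{i,Y} \omega_{K q_i^{-\eps}}\big( A_{G_{i,Y}} |g_{i,Y}|^2 \big) \\
	&\leq O(\sqrt\eta) + \sum_{i,Y} \omega_{K q_i^{-\eps}}\big( A_{G_{i,Y}} |h_{i,Y}|^2 \big),
\end{align*}
where the sums run over $1 \leq i \leq \Delta$ and non-empty $Y \in \calY_i$.
We take for the $h_j$ the non-zero functions $\Pi_\theta h_{i,Y}$,
where $\theta$ runs over the cosets of $G_{i,Y}^\perp$, and we set $I_j = q_i$.
Then (3) follows from~\eqref{eq:square} and subadditivity.
Property (1) holds because $G_{i,Y}^\perp$ has index $|G_{i,Y}|$,
and (2) holds because $\sum_Y \| h_{i,Y} \|_2^2 \leq 1$ for each $i$.
\end{proof}

Iteration gives the following statement, which contains Theorem~\ref{thm:inverse}.

\begin{proposition}
\label{prop:inverse}
Let $\eps, \eta \in (0,1)$, and let $N$ be large in terms of $\Delta,\eps,\eta$.
For every $f$ on $\T^\nu$ with spectrum in $S \cap 2B$, there is $\rho \in \calD$ such that
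\begin{align*}
	\int \rho \leq N^\eps \| f \|_2^2
	\qquad\text{and}\qquad
	\int_{|f|^2 > \rho} |f|^2 \leq \eta \| f \|_2^2.
\end{align*}
\end{proposition}

\begin{proof}
Let $h \neq 0$ have spectrum in $NB$, and let $r$ be the rank of $\Lambda(h)$.
This is an integer lattice with $r$ independent vectors of length $N^{O(1)}$.
Its covolume in its span, taken to be $1$ when $r = 0$,
therefore lies in $[1,N^{C_0}]$ for some $C_0 = C_0(\Delta)$.
Put
\begin{align*}
	\calH(h) = N^{(C_0+1)(r+1)} / \covol \Lambda(h).
\end{align*}
Then $1 \leq \calH(h) \leq N^{C_2}$, where $C_2 = (C_0+1)(2\Delta+1)$.
In Proposition~\ref{prop:descent} we have $\calH(h_j) \leq \calH(f)/I_j$.
Indeed, either the rank is unchanged and the covolume is multiplied by at least $I_j$,
or the rank drops and $\calH$ is divided by at least $N$.

We apply that proposition with the parameters $\eps_1 = \eps/(2C_2)$ and $\eta_1$,
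the latter to be chosen.
Let $\Omega(h) = \omega_K(|h|^2)$ with $K = \calH(h)^{\eps_1}/\eta_1$.
If the spectrum of $f$ is flat, then $|f|^2 \in \calD$
and $\Omega(f) \leq \eta_1 \|f\|_2^2$. Otherwise
\begin{align*}
	\Omega(f) \leq \eta_1 \| f \|_2^2 + \sum_j \Omega(h_j),
\end{align*}
and we treat each $h_j$ in the same way.
Each generation divides $\calH$ by at least $N^\delta$,
so there are at most $n_0 = \lceil C_2/\delta \rceil$ generations after the first.
For large $N$, all spectra stay inside $2C_1^{n_0+1} B \subset (\log N) B$.
Hence
\begin{align*}
	\Omega(f) \leq \eta_1 (1 + \Delta + \dots + \Delta^{n_0}) \| f \|_2^2.
\end{align*}
Since $n_0$ does not depend on $\eta_1$, we can choose $\eta_1$
so that the right-hand side is at most $\frac{\eta}{4} \|f\|_2^2$.
For large $N$ we also have $\calH(f)^{\eps_1}/\eta_1 \leq N^\eps$.
So there is $\rho_0 \in \calD$ with
\begin{align*}
	\int (|f|^2 - \rho_0)_+ + N^{-\eps} \int \rho_0 \leq \frac{\eta}{2} \| f \|_2^2.
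\end{align*}
We take $\rho = 2\rho_0$, and note that $|f|^2 \leq 2(|f|^2 - \rho_0)$ wherever $|f|^2 > \rho$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We normalize $\|a\|_2 = 1$, and we may assume that $N$ is large.
By Proposition~\ref{prop:models} we have $\| F_a \|_\infty \lesssim N^{k/2}$.
Together with $\|F_a\|_2 = 1$, this proves the theorem when $w = k$.
We assume from now on that $w < k$, and we put
\begin{align*}
	p_0 = 2 + \frac{4}{k-w}, \qquad E_\lambda = \{ |F_a| \geq \lambda \}.
\end{align*}
The theorem rests on a level set estimate, which we prove
by averaging over primes in the manner of Wei~\cite{Wei}.

\begin{proposition}
\label{prop:level}
For all $\lambda > 0$ and $\eps > 0$, we have
$|E_\lambda| \lesssim_\eps N^{\frac{wp_0}{2} - w + \eps} \lambda^{-p_0}$.
\end{proposition}

\begin{proof}
We may assume that $\eps < 1$ and $|E_\lambda| > 0$, so that $\lambda \lesssim N^{k/2}$.
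Let $\psi$ be a product of de la Vall\'ee Poussin kernels,
with $\|\psi\|_1 \lesssim 1$, $\wh\psi = 1$ on $B$ and $\wh\psi = 0$ outside $2B$.
Define
\begin{align*}
	g = \psi \ast \Big( 1_{E_\lambda} \frac{F_a}{|F_a|} \Big), \qquad h = \Pi_S g.
\end{align*}
Then $\|g\|_1 \lesssim |E_\lambda|$, $\|g\|_2 \lesssim |E_\lambda|^{1/2}$, and
\begin{align}
\label{eq:dual}
	\lambda |E_\lambda| \leq \langle g, F_a \rangle = \langle h, F_a \rangle \leq \| h \|_2.
\end{align}
Apply Proposition~\ref{prop:inverse} to $h$ with $\eta = \frac12$,
and let $h' = 1_{|h|^2 \leq \rho} \, h$.
Then $\langle h, h' \rangle \geq \frac12 \|h\|_2^2$.

Let $2 \leq Q \leq N$, and let $\ell \in [Q,2Q]$ be a prime.
The set $S_\ell$ consists of $O(\ell^k)$ classes.
By the Cauchy--Schwarz inequality, \eqref{eq:square} and~\eqref{eq:flatbound},
we have the pointwise bound
\begin{align}
\label{eq:sup}
	|\Pi_{S_\ell} h'|^2
	\lesssim \ell^k A_\ell |h'|^2
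	\leq \ell^k A_\ell \rho
	\lesssim_\eps Q^{k-w} N^{w + 2\eps} \| h \|_2^2.
\end{align}
Let $\widetilde\Pi$ be the average of the projections $\Pi_{S_\ell}$ over these primes.
Their number is $\gtrsim Q/\log Q$, so by Proposition~\ref{prop:models}
the symbol of $\widetilde\Pi$ differs from $1_S$ by $O(Q^{-1} \log^2 N)$ on $2B$.
Hence
\begin{align}
\label{eq:error}
	\| h - \widetilde\Pi g \|_2 \lesssim_\eps N^\eps Q^{-1} |E_\lambda|^{1/2}.
\end{align}
We insert~\eqref{eq:sup} and~\eqref{eq:error} into
\begin{align*}
	\tfrac12 \| h \|_2^2
	\leq \langle h, h' \rangle
	\leq \| g \|_1 \| \widetilde\Pi h' \|_\infty + \| h - \widetilde\Pi g \|_2 \| h \|_2.
\end{align*}
Dividing by $\|h\|_2$ and recalling~\eqref{eq:dual}, we obtain
\begin{align}
\label{eq:balance}
	\lambda |E_\lambda|
	\lesssim_\eps N^\eps Q^{\frac{k-w}{2}} N^{\frac{w}{2}} |E_\lambda|
	+ N^\eps Q^{-1} |E_\lambda|^{1/2}.
\end{align}

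Now define $Q$ by $Q^{k-w} = \lambda^2 N^{-w-4\eps}$, so that $Q \leq N$ for large $N$.
If $Q \geq 2$, the first term on the right of~\eqref{eq:balance}
equals $N^{-\eps} \lambda |E_\lambda|$ and can be absorbed. This leaves
\begin{align*}
	\lambda^2 |E_\lambda| \lesssim_\eps N^{2\eps} Q^{-2}
	\leq N^{10\eps} ( N^w / \lambda^2 )^{\frac{p_0}{2} - 1}.
\end{align*}
If $Q < 2$, the same bound follows from $\lambda^2 |E_\lambda| \leq 1$.
It remains to rename $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Integrating Proposition~\ref{prop:level} over $1 \leq \lambda \lesssim N^{k/2}$ gives
\begin{align}
\label{eq:critical}
	\| F_a \|_{p_0}^{p_0} \lesssim_\eps N^{\frac{wp_0}{2} - w + \eps}
	= N^{\frac{kp_0}{2} - (k+2) + \eps}.
\end{align}
For $2 \leq p \leq p_0$, we interpolate the first expression with $\|F_a\|_2 = 1$.
For $p > p_0$, we multiply the second by
$\|F_a\|_\infty^{p - p_0} \lesssim_p N^{k(p-p_0)/2}$.
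\end{proof}

\appendix

\section{Counting modulo primes}
\label{sec:count}

\begin{proof}[Proof of Proposition~\ref{prop:models}]
Let $V_\ell$ be the image of $V \cap \Z^d$ in $(\Z/\ell\Z)^d$.
We show that $|V_\ell| \lesssim \ell^k$, which is clear when $k = d$.
By B\'ezout's inequality, the degrees of the components of $V$ add up to $O(1)$.
So for each set of $k+1$ coordinates, the projection of $V$ lies in
a hypersurface of degree at most $D = O(1)$.
Expand the coefficients of its equation in a basis of their span over $\Q$.
This gives a non-zero rational polynomial in these $k+1$ variables
which vanishes on $V \cap \Z^d$.
We scale it to have coprime integer coefficients, so that it is non-zero modulo $\ell$.

Fix a monomial order.
The functions from $V_\ell$ to $\Z/\ell\Z$ are spanned by the monomials
which have all exponents less than $\ell$, and which are not divisible by
the leading monomial modulo $\ell$ of any of these polynomials.
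Such a monomial has at most $k$ exponents that are at least $D$.
There are $O(\ell^k)$ of them, which proves the bound.
The number of classes in $S_\ell$ is at most $|V_\ell|$,
and a prime $\ell \in (2N,4N]$ gives $|S \cap B| \leq |V_\ell| \lesssim N^k$.

Now let $\xi \in NB$ be an integer point.
If $\xi \notin \calV$, some equation of $\calV$ takes a non-zero value
of size $N^{O(1)}$ at $\xi$, and $\xi \in S_\ell$ forces $\ell$ to divide it.
If $\xi \in S$, some equation of $W$ takes such a value,
and $\xi \notin S_\ell$ forces $\ell$ to divide it.
If $\xi \in \calV \smallsetminus S$, then $\xi$ lies in no $S_\ell$.
In each case there are $O(\log N)$ exceptional primes.
\end{proof}

\section{Sharpness and quadratic forms}
\label{sec:sharp}

Here $\bfP$, $V$ and $W$ are fixed, $N$ is large,
and constants may depend on these data and on $p$.

Let $L$ be a flat of dimension $w$.
It has $\asymp N^w$ integer points in $[-N,N]^d$.
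Since $L \not\subset W$, all but $o(N^w)$ of them belong to $X$.
Let $a$ be the indicator function of those that do.
The frequencies of $F_a$ lie in a translate of a fixed lattice of rank $w$,
in which they have coordinates $O(N)$.
So $|F_a| \gtrsim N^w$ on a set of measure $\gtrsim N^{-w}$, and
\begin{align}
\label{eq:lower1}
	\| F_a \|_p^p \gtrsim N^{\frac{wp}{2} - w} \| a \|_2^p.
\end{align}

Suppose now that $X = \Z^d$ and that $\bfP$ is a single quadratic form $R$.
The flats are the integer translates of the rational subspaces on which $R$ vanishes.
When $a = 1_{[-N,N]^d}$, we have $|F_a| \gtrsim N^d$ on a box of measure
$\gtrsim N^{-(d+2)}$ about the origin, and so
\begin{align}
\label{eq:lower2}
	\| F_a \|_p^p \gtrsim N^{\frac{dp}{2} - (d+2)} \| a \|_2^p.
\end{align}
The form $n_1^2 + \dots + n_{k-w}^2$ on $\Z^k$ therefore attains
both terms of~\eqref{eq:main}, for any given $w < k$.

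\begin{proof}[Proof of Corollary~\ref{cor:witt}]
We have just seen that $w$ is the Witt index of $R$, and $k = d$.
Theorem~\ref{thm:main} gives the bound for $p \leq p_0 = \frac{2(d-w+2)}{d-w}$.
Let $p > p_0$ and $\|a\|_2 = 1$.
Since $p_0 \geq \frac{2(d+2)}{d}$, the set where $|F_a| \geq CN^{d/4}$
is handled by~\eqref{eq:HH}.
By~\eqref{eq:critical}, its complement contributes
\begin{align*}
	\lesssim_\eps N^{\frac{d}{4}(p - p_0)} N^{\frac{dp_0}{2} - (d+2) + \eps},
\end{align*}
which is at most $N^{\frac{dp}{2} - (d+2)}$ when $\eps \leq \frac{d}{4}(p - p_0)$.
Sharpness follows from~\eqref{eq:lower1} and~\eqref{eq:lower2}.
\end{proof}

\end{document}
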